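\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Cplx}{\mathfrak{K}\Phi_q(m)}
\newcommand{\Lk}{\mathfrak{L}}
\newcommand{\CC}{\mathcal{CC}}
\newcommand{\tup}{\mathbf{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\id}{\mathrm{id}}

\title{Cosystolic expansion of Chevalley coset complexes\\ in every type and dimension}
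\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Chevalley coset complexes of Kaufman--Oppenheim and O'Donnell--Pratt are explicit bounded-degree spectral high-dimensional expanders, with one family for each root system. Their cosystolic expansion had been established only up to degree~$1$: in type~$A$, and, by a computer-assisted argument of O'Donnell and Singer, in type~$B_3$ over large fields of characteristic~$5$.

We prove cosystolic expansion for every irreducible root system of rank $d\ge3$, in every degree $j\le d-2$, over every large finite field of odd characteristic~$p$. The constants depend only on~$d$. The coefficients may be any abelian group in which $p$ is invertible, such as~$\F_2$. We show that this hypothesis cannot be dropped, and we confirm the conjecture of O'Donnell and Singer that the small $B_3$ link is never simply connected. The proof uses neither group presentations nor a computer. It rests on an exactness theorem for the fixed spaces of all connected subgroups of a unipotent group.
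\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{high-dimensional expander} (HDX) is a simplicial complex that is well connected in a spectral or a topological sense. The topological notions, coboundary and cosystolic expansion, drive Gromov's overlap theorem~\cite{Gro10} and recent agreement tests. They are much harder to verify than the spectral notion. Among the simplest bounded-degree spectral HDXs are the coset complexes of Kaufman and Oppenheim~\cite{KO18}, of type~$A_d$, and their extension to the other Chevalley groups by O'Donnell and Pratt~\cite{OP22}. This paper establishes their topological expansion.

\paragraph*{Results in degree one.}
Kaufman and Oppenheim~\cite{KO21} proved cosystolic expansion in degree~$1$ for type~$A_3$. Kaufman, Oppenheim and Weinberger~\cite{KOW24} and O'Donnell and Singer~\cite{OS25} obtained stronger degree-$1$ results in type~$A_d$, with nonabelian coefficients. Outside type~$A$, the one result we know is that of O'Donnell and Singer~\cite{OS24}. It treats type~$B_3$ with $\F_2$ coefficients, when the field size is a large power of~$5$. Dikstein and Dinur~\cite{DD23} note that degrees $j\ge2$ are open for the complexes of~\cite{KO18}, and they ask whether the complexes of~\cite{OP22} are cosystolic expanders.

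\paragraph*{A related family.}
More is known for the Kac--Moody--Steinberg (KMS) complexes of~\cite{GV24}, whose links sit inside finite spherical buildings. Oppenheim and Valentiner-Branth~\cite{OV25} proved cosystolic expansion in all degrees $j\le d-2$ when these buildings are of classical type. That theorem is an input to the bounded-degree coboundary expanders of~\cite{OAI26}; see also~\cite{DOV26} for swap expansion. The building geometry does not carry over to the links of~\cite{KO18,OP22}, whose groups have polynomial entries. Indeed, some of those links are not even simply connected.

\subsection{The main theorem}

\begin{definition}[The Chevalley coset complexes, \cite{OP22}]\label{def:main}
Let $\Phi$ be an irreducible root system of rank $d\ge3$ with base~$\Pi$. Put $\omega=-\sum_{\alpha\in\Pi}\alpha$ and $\mathcal S=\Pi\cup\{\omega\}$. Let $q$ be a power of an odd prime~$p$, and write $\F_{q^m}$ as a quotient of $\F_q[t]$. Let $G$ be the universal Chevalley group of type $\Phi$ over $\F_{q^m}$, with root elements $x_\zeta(\cdot)$. For $\eta\in\mathcal S$ put
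\[
H_\eta=\langle\, x_\zeta(a+bt):\ \zeta\in\mathcal S\setminus\{\eta\},\ a,b\in\F_q\,\rangle .
\]
Then $\Cplx$ is the $d$-dimensional coset complex of $G$ with respect to the $H_\eta$. We always assume $m\ge m_0(\Phi)$, a constant given in Section~\ref{sec:complexes}. For $B_3$ it equals~$6$.
\end{definition}

For fixed $\Phi$ and $q$ this is a strongly explicit family of bounded degree. We say that \emph{$p$ is invertible} in an abelian group $\Gamma$ if multiplication by $p$ is a bijection of~$\Gamma$.

\begin{theorem}[Main]\label{thm:main}
For every $d\ge3$ there are $\eps_0,\mu_0>0$ and $q_0$ with the following property. Let $\Phi$ be irreducible of rank~$d$, let $q\ge q_0$ be a power of an odd prime~$p$, and let $\Gamma$ be an abelian group in which $p$ is invertible. Then $\Cplx$ has $j$-cosystolic expansion at least $(\eps_0,\mu_0)$ over~$\Gamma$, for all $0\le j\le d-2$.
\end{theorem}

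Thus the $(d-1)$-skeleton is a cosystolic expander over $\F_2$ for every large odd~$q$. The main theorem of~\cite{OS24} is the case $\Phi=B_3$, $q=5^k$, $\Gamma=\F_2$.

\begin{corollary}\label{cor:main}
There is $c=c(d)>0$ such that, for odd $q\ge q_0$ and all large~$m$, every continuous map from the $(d-1)$-skeleton of $\Cplx$ to $\mathbb R^{d-1}$ covers some point with at least a $c$ fraction of the $(d-1)$-faces.
\end{corollary}

One would like to allow every abelian group~$\Gamma$, as one can for the classical KMS complexes. That statement is false.

\begin{theorem}[The hypothesis on $\Gamma$ is needed]\label{thm:sharp}
Let $q$ be a power of an odd prime~$p$.
\begin{enumerate}
\item[(a)] The small link of the $B_3$ complex has $H^1(\,\cdot\,;\F_p)\ne0$, and so does its ungraded version. In particular neither is simply connected.
\item[(b)] Let $\Phi=D_d$ with $d\ge5$. Over $\F_p$, either the $2$-cocycle expansion of $\Cplx$ is at most $4\binom{d+1}{3}/q^2$, or some $3$-cocycle that is not a coboundary has norm $O_{d,q}(1/|G|)$. Hence Theorem~\ref{thm:main} fails for $\Gamma=\F_p$.
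\item[(c)] Let $\Phi=D_d$ with $d\ge5$, and let $q$ be large. The links of all nonempty faces are coboundary expanders over $\Gamma$ if and only if $p$ is invertible in~$\Gamma$.
\end{enumerate}
\end{theorem}

Part~(a) was conjectured in~\cite{OS24}, on the basis of computations for small~$q$.

\begin{remark}
Our proof is by compactness and gives no explicit values for $\eps_0,\mu_0,q_0$. We do not treat nonabelian coefficients, or the top degree $j=d-1$. Theorem~\ref{thm:sharp} also leaves open whether particular types, notably $A_d$ in degrees $j\ge2$, expand over~$\F_p$.
\end{remark}

\subsection{From the links to the whole complex}

As in the earlier work, the local-to-global theorem reduces Theorem~\ref{thm:main} to coboundary expansion of the links, with a constant independent of~$q$. The links are coset complexes $\Lk^\kappa_I(q)$ of unipotent groups, defined in Section~\ref{sec:unip}. Here $I$ is a linearly independent set of roots, and $\kappa$ bounds the degrees of the entries. The links of $\Cplx$ have $\kappa=1$. Call a field \emph{admissible} for $\Phi$ if its characteristic is not~$2$ when $\Phi$ has a multiple bond, and not~$3$ when $\Phi$ has a component~$G_2$.

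\begin{theorem}[Key technical theorem]\label{thm:key}
Let $\Phi$ be a reduced root system, $I\subset\Phi$ linearly independent, and $\kappa\ge0$ an integer. There are $\beta>0$ and $q_1$ such that $\Lk^\kappa_I(q)$ is a $\beta$-coboundary expander over~$\Gamma$ whenever $q\ge q_1$, the field $\F_q$ is admissible, and its characteristic is invertible in~$\Gamma$.
\end{theorem}

When $\kappa=0$ and $I$ is a base, $\Lk^\kappa_I(q)$ is the complex of chambers opposite a fixed chamber in a spherical building. So, for these coefficients, Theorem~\ref{thm:key} also covers the KMS links of exceptional type, which are not treated in~\cite{OV25}.

The proofs in~\cite{KO21,OS24} fill short loops by deriving relations in the unipotent group, and in~\cite{OS24} the derivations start from a rank computation over~$\F_5$. That approach is tied to degree~$1$ and must be redone for each root system. We take a different route.

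\subsection{The new technique, part I: Using all connected subgroups}

A cochain on a link is a list of functions on a unipotent group~$U$, each invariant under a certain subgroup. Vanishing of cohomology says that these spaces of invariant functions are in general position. Over $\mathbb C$ this follows from Garland's method~\cite{Gar73}, because the spaces meet at nearly right angles. Over $\F_2$ there are no angles.

We instead consider \emph{all} connected algebraic subgroups $K\le U$ at once. We form the chain complex of their inclusion poset, with coefficients in the $K$-invariant functions, and prove that it is exact. If it were not, take its highest nonzero homology group and argue in three steps.
\begin{enumerate}
\item Since $U$ is nilpotent, some nonzero class is fixed by a subgroup $L$ of positive dimension.
\item Since $p$ is invertible, this class is represented by an $L$-invariant cycle.
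\item Such a cycle involves only subgroups $K$ normalized by~$L$. The inclusions $K\le KL\ge L$ then contract it, a contradiction.
\end{enumerate}
Step~1 is a module version of the differencing in Bergelson's PET induction~\cite{Ber87}. Step~3 is Quillen's conical contraction~\cite{Qui78}. The overall shape resembles the acyclicity lemma of Peskine and Szpiro~\cite{PS73}.

\subsection{The new technique, part II: Making it quantitative}

To get expansion, we take an ultraproduct of hypothetical counterexamples and work modulo functions whose support has density $O(\eps)$. Coboundary expansion then becomes plain exactness. The price is paid in Step~2: averaging over $L$ does not respect small supports. We replace averaging by a correction procedure for approximate cocycles of $p$-groups (Lemma~\ref{lem:stable}). It is in the spirit of self-correction~\cite{BLR93}, and it uses the heavy faces of~\cite{KKL14,EK16}. Finally, when $p$ is small, products of connected groups can fall short by a finite index. We therefore use functions invariant under some finite-index subgroup of~$K$, and return to true invariants at the end.

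\section{Preliminaries}

\subsection{Expansion definitions}

Let $X$ be a finite pure $d$-dimensional simplicial complex and $\Gamma$ an abelian group. We write $C^j$, $Z^j$ and $B^j$ for the cochains, cocycles and coboundaries over~$\Gamma$, with $C^{-1}=\Gamma$. The norm $\|f\|$ of $f\in C^j$ is the probability that $f$ is nonzero on a random $j$-face of a uniformly random $d$-face. Distances refer to this norm.

\begin{definition}
$X$ is a \emph{$\beta$-coboundary expander} over $\Gamma$ if $\|\delta f\|\ge\beta\dist(f,B^j)$ for all $0\le j<d$ and $f\in C^j$. Its \emph{$j$-cocycle expansion} is the largest $\eps$ such that $\|\delta f\|\ge\eps\dist(f,Z^j)$ for all $f\in C^j$. It has \emph{$j$-cosystolic expansion at least $(\eps,\mu)$} if its $j$-cocycle expansion is at least $\eps$ and every $f\in Z^j\setminus B^j$ has $\|f\|\ge\mu$.
\end{definition}

$X$ is a \emph{$\lambda$-local spectral expander} if, for every link of dimension at least~$1$ (including $X$ itself), the weighted random walk on its $1$-skeleton has second eigenvalue at most~$\lambda$.

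\subsection{Local conditions for cosystolic and topological expansion}

The next theorem is due to Evra and Kaufman~\cite{EK16} over~$\F_2$. It was extended to other coefficients in~\cite{KM21,DD23}, and the constants of~\cite{DD23} depend on neither $\Gamma$ nor the vertex degrees.

\begin{theorem}\label{thm:ltg}
For all $d$ and $\beta>0$ there are $\lambda,\eps,\mu>0$ such that the following holds for every abelian group~$\Gamma$. Let $X$ be a $d$-dimensional $\lambda$-local spectral expander in which the link of every nonempty face is a $\beta$-coboundary expander over~$\Gamma$. Then $X$ has $j$-cosystolic expansion at least $(\eps,\mu)$ over $\Gamma$ for all $0\le j\le d-2$.
\end{theorem}

\begin{theorem}[\cite{Gro10,DKW18}]\label{thm:overlap}
For all $D$ and $\eps,\mu>0$ there is $c>0$ such that the following holds. Let $(Y_m)$ be a growing family of $D$-dimensional complexes of bounded degree, with $j$-cosystolic expansion at least $(\eps,\mu)$ over $\F_2$ for all $j<D$. Then for large~$m$, every continuous map $Y_m\to\mathbb R^D$ covers some point with at least a $c$ fraction of the $D$-faces.
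\end{theorem}

\subsection{Coset complexes}

Given subgroups $(H_i)_{i\in I}$ of a group~$G$, the \emph{coset complex} $\CC(G;(H_i))$ has the cosets $gH_i$ as its vertices of type~$i$, and the sets $\{gH_i:i\in I\}$ as its top faces. The faces with type set $T$ correspond to the cosets of $\bigcap_{i\in T}H_i$, and $G$ permutes them transitively.

\subsection{Ultraproducts}

Fix a nonprincipal ultrafilter on~$\N$. A set, map or subgroup is \emph{internal} if it is an ultraproduct of sets, maps or subgroups. Constants such as~$C$, and the word ``finite'', always refer to ordinary integers. We use two standard principles. By \emph{transfer} (\L o\'s's theorem), statements about finite objects apply to their ultraproducts; in particular, choices can be made internally. By \emph{saturation}, an internal set covered by countably many internal sets is covered by finitely many of them.

\section{Chevalley coset complexes and their links}

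\subsection{Unipotent subgroups}\label{sec:unip}

Fix a reduced root system~$\Phi$, a linearly independent set $I\subset\Phi$, and an integer $\kappa\ge0$. For $J\subseteq I$, let $J^+$ be the set of roots that are nonnegative integer combinations of~$J$. The \emph{height} $\hgt\zeta$ of $\zeta\in I^+$ is the sum of its coefficients. For a field~$\F$, define the following subset of the Chevalley group over $\F[t]$:
\[
U_J(\F)=\Bigl\{\prod_{\zeta\in J^+}x_\zeta(f_\zeta)\ :\ f_\zeta\in\F[t],\ \deg f_\zeta\le\kappa\hgt\zeta\Bigr\}.
\]
The product is taken in a fixed order of increasing height. By Chevalley's commutator formula, $U_J(\F)$ is a nilpotent group, and the $f_\zeta$ are unique~\cite[Lemma~17]{Ste16}. In particular $U_J\cap U_{J'}=U_{J\cap J'}$. Take the coefficients of the $f_\zeta$ as coordinates. Then $U_I$ is a connected unipotent algebraic group, whose group law is given by integer polynomials, and each $U_J$ is a connected closed subgroup. We write $U_i$ for $U_{\{i\}}$, and put
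\[
\Lk^\kappa_I(q)=\CC\bigl(U_I(\F_q);\ (U_{I\setminus\{i\}}(\F_q))_{i\in I}\bigr).
\]

Only the following two properties of these groups will be used. The first is from~\cite{OP22}.

\begin{lemma}\label{lem:structure}
Let $\F$ be admissible and $J\subseteq I$.
\begin{enumerate}
\item[(a)] $U_J(\F)$ is generated by the groups $U_i(\F)$ with $i\in J$.
\item[(b)] If $\F$ is infinite, then every finite quotient of $U_J(\F)$ is abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U^{(h)}$ be the normal subgroup of $U_J(\F)$ formed by the roots of height at least~$h$. Let $\zeta\in J^+$ have height $h\ge2$. Since $(\zeta,\zeta)>0$, some $\eta\in J$ occurs in $\zeta$ and has $(\zeta,\eta)>0$. Then $\zeta'=\zeta-\eta$ lies in~$J^+$. For $a\le\kappa$, $b\le\kappa(h-1)$ and $u,v\in\F$ we have
\[
[x_\eta(ut^a),\,x_{\zeta'}(vt^b)]\equiv x_\zeta(c\,uv\,t^{a+b})\pmod{U^{(h+1)}}.
\]
The structure constant $c$ is nonzero in~$\F$, by admissibility. Every exponent up to $\kappa h$ has the form $a+b$. So these commutators generate $U^{(h)}/U^{(h+1)}$, and (a) follows by induction on~$h$.

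For (b), let $A$ be a normal subgroup of finite index. For each $\eta$ and~$a$, it contains $x_\eta(ut^a)$ for some $u\ne0$. Hence it contains the commutator above for every~$v$. Thus $U^{(h)}\le AU^{(h+1)}$ for all $h\ge2$, which gives $U^{(2)}\le A$.
\end{proof}

\subsection{The complexes, and the proof of Theorem~\ref{thm:main}}\label{sec:complexes}

Return to Definition~\ref{def:main}. Every proper subset $I\subset\mathcal S$ is linearly independent. Let $m_0(\Phi)$ be one more than the largest height of a root in any~$I^+$. The following theorem is stated in~\cite{OP22} for prime fields. As noted in~\cite{OS24}, its proof applies to every odd~$q$.

\begin{theorem}[{\cite[Theorems~3.6 and~3.18, Corollary~3.7]{OP22}}]\label{thm:op}
In $\Cplx$, the faces with type set $\mathcal S\setminus I$, for $I\subsetneq\mathcal S$, correspond to the cosets of $U_I(\F_q)$ with $\kappa=1$. Their links are isomorphic to $\Lk^1_I(q)$. If $q>2d^2$, then $\Cplx$ is a $\lambda$-local spectral expander with $\lambda=1/(\sqrt{q/2}-d+1)$.
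\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}, assuming Theorem~\ref{thm:key}]
For a given~$d$ there are finitely many pairs $(\Phi,I)$. Every field of odd characteristic is admissible, since $d\ge3$ excludes~$G_2$. So Theorem~\ref{thm:key} gives one $\beta>0$ that works for all links, once $q$ is large. Take $\lambda,\eps_0,\mu_0$ from Theorem~\ref{thm:ltg}. By Theorem~\ref{thm:op}, the spectral hypothesis holds for all large~$q$. This proves Theorem~\ref{thm:main}.

Every $(d-1)$-face lies in exactly $q^2$ top faces. Hence the $(d-1)$-skeleton has the same norms as $\Cplx$, and Theorem~\ref{thm:overlap} gives the corollary.
\end{proof}

\section{Two lemmas about nilpotent groups}

\subsection{Fixed vectors in subquotients}

For a module $M$ over a group, $M^A$ denotes the vectors fixed by the subgroup~$A$.

\begin{lemma}\label{lem:nilpotent}
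Let $N$ be a nilpotent group and $\mathcal A$ a family of subgroups. Let $M$ be a $\Z[N]$-module generated by $\bigcup_{A\in\mathcal A}M^A$. Then every nonzero subquotient of $M$ contains a nonzero vector fixed by some $A\in\mathcal A$.
\end{lemma}

\begin{proof}
Quotients of $M$ inherit the hypothesis, so it is enough to treat a nonzero submodule~$Q$. We use the following observation, valid over any ring.
\begin{quote}
$(*)$ If $M$ is a sum of submodules~$M_i$, then some nonzero submodule of $Q$ embeds in a quotient of one~$M_i$.
\end{quote}
To see this, choose $M_1,\dots,M_k$ with $k$ minimal such that $Q\cap(M_1+\dots+M_k)\ne0$. This intersection embeds in $(M_1+\dots+M_k)/(M_1+\dots+M_{k-1})$, which is a quotient of~$M_k$.

By $(*)$ we may assume that $M$ is generated by $M^A$ for a single~$A$. We show that $Q^A\ne0$. As $N$ is nilpotent, there is a series $A=N_e\trianglelefteq\dots\trianglelefteq N_1\trianglelefteq N_0=N$, and we induct on~$e$. If $e=0$, then $N$ acts trivially. Otherwise $M$ is the sum, over $g\in N$, of the $N_1$-submodules generated by $gM^A$. The vectors in $gM^A$ are fixed by $gAg^{-1}$, which has a series of length $e-1$ in~$N_1$. By $(*)$ and induction, $Q$ contains a vector $v\ne0$ fixed by some $gAg^{-1}$. Then $g^{-1}v\in Q^A$.
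\end{proof}

\subsection{Correcting approximate cocycles}

Let $Y$ be a finite set. We consider integer combinations of tuples from~$Y$, including the empty tuple, with the boundary map
\[
\partial(y_0,\dots,y_i)=\sum_k(-1)^k(y_0,\dots,\widehat{y_k},\dots,y_i).
\]
Functions on tuples are extended linearly, and $\delta\varphi=\varphi\circ\partial$. A \emph{subtuple} is a subsequence, possibly empty.

Let $B\subseteq Y^n$ and $0<\theta<1$. For a tuple $\tup$ of length $i\le n$, let $\rho_B(\tup)$ be the probability that a uniformly random extension of $\tup$ to length $n$ lies in~$B$. Call $\tup$ \emph{heavy} if $\rho_B(\tup)\ge\theta^{n-i}$, and \emph{light} otherwise. A tuple of length $n$ is heavy exactly when it lies in~$B$. If $\tup$ is light and $i<n$, then by Markov's inequality $(\tup,y)$ is heavy for less than a $\theta$ fraction of $y\in Y$.

\begin{lemma}\label{lem:prism}
For every $n$ there are $M$ and $\theta$ with the following property. Let a group $P$ act freely on~$Y$, let $B\subseteq Y^n$ be $P$-invariant, and suppose the empty tuple is light. Then there are $P$-equivariant linear maps $\pi$ and~$h$, defined on tuples of length at most~$n$, with $\partial\pi=\pi\partial$ and $\partial h+h\partial=\id-\pi$, such that:
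\begin{enumerate}
\item[(i)] each $h(\tup)$ is a signed sum of at most $M$ tuples;
\item[(ii)] for $\tup\in Y^n$, no tuple of $B$ occurs in $\pi(\tup)$;
\item[(iii)] for $\tup\in Y^{n-1}$ with no heavy subtuple, no tuple of $B$ occurs in $h(\tup)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in Y$ and a tuple $\mathbf s$ of length~$i$, put $k_y(\mathbf s)=(-1)^i(\mathbf s,y)$. Then $\partial k_y+k_y\partial=\id$. Let $\pi$ fix the empty tuple and let $h$ send it to~$0$. By induction on length, define
\[
\pi(\tup)=k_{y(\tup)}(\pi\partial\tup),\qquad h(\tup)=k_{y(\tup)}(\tup-h\partial\tup),
\]
where $y(\tup)\in Y$ is chosen below. For any choice we have $\partial\pi\tup=\pi\partial\tup$. Inductively $\partial(\tup-h\partial\tup)=\pi\partial\tup$, so $\partial h\tup=\tup-h\partial\tup-\pi\tup$.

The total number of terms in $\tup$, $\pi\partial\tup$ and $h\partial\tup$ is at most some $M=M(n)$. Take $\theta<1/M$. By the union bound we can choose $y(\tup)$ so that each of these terms which is light and shorter than $n$ stays light when $y(\tup)$ is appended. As $P$ acts freely on nonempty tuples, the choice can be made equivariantly. By induction, all terms of $\pi(\tup)$ are light. Likewise all terms of $h(\tup)$ are light when $\tup$ is shorter than $n$ and has no heavy subtuple.
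\end{proof}

Now let a finite group $L$ act on a finite set~$\Omega$, permuting the blocks of a partition $\Omega=\bigsqcup_\tau\Omega_\tau$. It acts on $\Gamma^\Omega$, and on tuples from $L$ by left multiplication. For $v\in\Gamma^\Omega$, let $\|v\|_\tau$ be the fraction of points of $\Omega_\tau$ at which $v$ is nonzero.

\begin{lemma}\label{lem:stable}
For all $a\ge1$ and $C$ there is $C'$ with the following property. Let $L$ be a $p$-group, with $p$ invertible in~$\Gamma$, and let $\gamma\ge0$. Let $c:L^{a+1}\to\Gamma^\Omega$ be $L$-equivariant. Suppose each $c(\tup)$ is nonzero on at most $C$ blocks, and $\|\delta c(\tup)\|_\tau\le\gamma$ for all $\tup$ and~$\tau$. Then there is an $L$-equivariant $b:L^a\to\Gamma^\Omega$ such that each $b(\tup)$ is nonzero on at most $C'$ blocks, and
\[
\|(c-\delta b)(\tup)\|_\tau\le C'\gamma\qquad\text{for all $\tup$ and $\tau$.}
\]
\end{lemma}

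\begin{proof}
Take $M,\theta$ that work in Lemma~\ref{lem:prism} for $n=a+1$ and $n=a+2$. For a block~$\tau$, let $B_\tau\subseteq L^{a+1}$ be the set of $\tup$ for which $c(\tup)$ is nonzero on~$\Omega_\tau$. For every tuple $\mathbf s$ of length at most $a+1$ we have $\sum_\tau\rho_{B_\tau}(\mathbf s)\le C$. Hence $\mathbf s$ is heavy for at most $C\theta^{-a-1}$ of the sets~$B_\tau$. Call $\tau$ \emph{common} if the empty tuple is heavy for~$B_\tau$, and \emph{rare} otherwise. The common blocks form an $L$-invariant set of size at most $C\theta^{-a-1}$.

\emph{Rare blocks.} Apply Lemma~\ref{lem:prism} to $B_\tau$, with $Y=L$ and $P$ the stabilizer of~$\tau$. Do this for one $\tau$ in each orbit, and transport the maps $\pi_\tau,h_\tau$ to the rest of the orbit. On $\Omega_\tau$ put $b(\tup)=c(h_\tau\tup)$. This is equivariant. By~(ii), on $\Omega_\tau$ we have
\[
(c-\delta b)(\tup)=c(\pi_\tau\tup)+\delta c(h_\tau\tup)=\delta c(h_\tau\tup).
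\]
By (i) this has norm at most $M\gamma$. By~(iii), $b(\tup)$ vanishes on $\Omega_\tau$ unless a subtuple of $\tup$ is heavy for~$B_\tau$. That happens for at most $2^aC\theta^{-a-1}$ blocks.

\emph{Common blocks.} Let $y$ be a point of a common block, with stabilizer $P\le L$. Put $\varphi(\tup)=c(\tup)(y)$, a $P$-invariant function, and let $B_y\subseteq L^{a+2}$ be the support of~$\delta\varphi$. If the empty tuple is heavy for~$B_y$, put $b(\tup)(y)=0$. Otherwise take $\pi,h$ from Lemma~\ref{lem:prism} for $B_y$ and~$P$. By~(ii), $\delta(\varphi\pi)=(\delta\varphi)\pi=0$. Therefore $\varphi\pi=\delta\psi$ for the $P$-invariant function
\[
\psi(\tup)=\frac1{|P|}\sum_{g\in P}\varphi\pi(g,\tup).
\]
Put $b(\tup)(y)=\psi(\tup)+\varphi(h\tup)$, so that $(c-\delta b)(\tup)(y)=\delta\varphi(h\tup)$. Do this for one $y$ in each orbit and extend equivariantly.

In both cases $(c-\delta b)(\tup)(y)=0$ unless some subtuple $\mathbf s$ of $\tup$ is heavy for~$B_y$; in the second case this is~(iii). For fixed~$\mathbf s$, the average of $\rho_{B_y}(\mathbf s)$ over $y\in\Omega_\tau$ is at most~$\gamma$. By Markov's inequality, $\|(c-\delta b)(\tup)\|_\tau\le2^{a+1}\theta^{-a-2}\gamma$.
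\end{proof}

\section{Passing to the limit}\label{sec:limit}

Fix $\Phi$, $I$ and~$\kappa$. Let $q_n\to\infty$ be sizes of admissible fields, and let $\Gamma_n$ be abelian groups with the characteristic of $\F_{q_n}$ invertible in~$\Gamma_n$. Let $\F$ and $\Gamma$ be the ultraproducts of the $\F_{q_n}$ and the~$\Gamma_n$. The field $\F$ is infinite, perfect and admissible. From here until the appendix we write $U_J=U_J(\F)$ and $U=U_I$. These are the ultraproducts of the corresponding finite groups.

Let $A\le K$ be internal subgroups of $U$ with finite index. Either the index is~$1$, or the characteristics are almost all equal to one prime and the index is a power of it. In both cases \emph{the index is invertible in~$\Gamma$}.

\subsection{Algebraic subgroups}

Call $K\le U$ \emph{algebraic} if it is the group of $\F$-points of a connected closed $\F$-subgroup. Since $\F$ is perfect, that group is isomorphic to an affine space as a variety~\cite[Chapter~14]{Spr98}. So $K$ is Zariski dense in it, as is every finite-index subgroup of~$K$, and $K$ has internal cardinality $|\F|^{\dim K}$. We identify the two groups. Dimension increases strictly along inclusions.

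\begin{fact}\label{fact:alg}\leavevmode
\begin{enumerate}
\item[(a)] For each~$C$, the algebraic subgroups cut out by equations of degree at most $C$ form an internal family. This holds because geometric irreducibility is a first-order condition in bounded degree~\cite{vdDS84}. Conjugation increases the degree by at most a constant factor.
\item[(b)] If $K_0<K_1$ are algebraic, there is an algebraic $H$ with $K_0<H\le K_1$ that normalizes~$K_0$. Take the identity component of the normalizer~\cite[\S17.4]{Hum75}.
\item[(c)] If $H,K$ are algebraic and a finite-index subgroup of $H$ normalizes~$K$, then $H$ normalizes~$K$, because normalizers are closed. In this case the product of the two algebraic groups is closed and connected. We write $K\vee H$ for its group of $\F$-points.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:join}
In the situation of~(c), let $A\le K$ and $A'\le H$ be internal subgroups of finite index. Then $\langle A,A'\rangle$ is internal and has finite index in $K\vee H$.
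\end{lemma}

\begin{proof}
We have $|K\cap H|\le C|\F|^{\dim K+\dim H-\dim(K\vee H)}$ for some~$C$. So the internal set $E=AA'$ has size at least $|A||A'|/|K\cap H|\ge c\,|K\vee H|$, for some real $c>0$. Choose a maximal family of disjoint translates $g_iE$ with $g_i\in\langle A,A'\rangle$. It has at most $1/c$ members. By maximality $\langle A,A'\rangle=\bigcup_i g_iEE^{-1}$. This set is internal, and it has density at least~$c$.
\end{proof}

\subsection{Functions modulo small supports}

Let $V$ be the group of internal functions $v:U\to\Gamma$, with the action $(uv)(y)=v(yu)$. Let $\|v\|$ be the density of the support of~$v$, a hyperreal number. Fix any hyperreal $\eps\ge0$ and put
\[
V_\eps=\{v:\|v\|\le C\eps\text{ for some }C\in\N\},\qquad W=V/V_\eps .
\]

\begin{lemma}\label{lem:lift}
For every internal subgroup $A\le U$, the map $V^A\to W^A$ is onto.
\end{lemma}

\begin{proof}
Let $v$ represent an element of~$W^A$. By saturation, one $C$ satisfies $\|av-v\|\le C\eps$ for all $a\in A$. So $v(ya)\ne v(y)$ for at most a $C\eps$ fraction of the pairs $(y,a)$. On each coset $yA$, replace $v$ by its most frequent value. This changes $v$ on at most a $C\eps$ fraction of~$U$.
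\end{proof}

For algebraic~$K$, let $V[K]$ and $W[K]$ consist of the vectors fixed by \emph{some internal finite-index subgroup} of~$K$. That subgroup may be taken normal in~$K$. Lemma~\ref{lem:lift} shows that $W[K]$ is the image of $V[K]$. If $K\le K'$, then $W[K']\subseteq W[K]$.

\subsection{A sufficient theorem}

For an algebraic subgroup~$K_0$, define a chain complex $D=D(K_0)$ by
\[
D_s=\bigoplus_{K_0<K_1<\dots<K_s}W[K_s],\qquad
\partial(K_1,\dots,K_s;w)=\sum_{i=1}^s(-1)^i(K_1,\dots,\widehat{K_i},\dots,K_s;w).
\]
The sum runs over chains of algebraic subgroups starting at~$K_0$, and $D_0=W[K_0]$. We have $D_s=0$ for $s>\dim U$, and
\[
H_0(D)=\overline W[K_0]:=W[K_0]\Big/\sum_{K>K_0}W[K].
\]

\begin{theorem}[Exactness]\label{thm:exact}
For every algebraic $K_0$ and every $s\ge1$, we have $H_s(D(K_0))=0$.
\end{theorem}

We prove this in Section~\ref{sec:exact}. First we deduce Theorem~\ref{thm:key} from it. For algebraic~$H$, let $W_e[H]$ be the sum of the $W[K]$ over algebraic $K\ge H$ with $\dim K\ge e$.

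\begin{corollary}\label{cor:graded}
The natural map
\[
\bigoplus_{K\ge H,\ \dim K=e}\overline W[K]\ \longrightarrow\ W_e[H]/W_{e+1}[H]
\]
is an isomorphism.
\end{corollary}

\begin{proof}
Let $E^e$ be the chain complex of the poset $\{K\ge H:\dim K\ge e\}$ in which a chain $K_0<\dots<K_s$ has coefficients in $W[K_s]$. Here the boundary may omit any~$K_i$, including~$K_0$. The quotient $E^e/E^{e+1}$ is the direct sum of the complexes $D(K)$ with $K\ge H$ and $\dim K=e$. By Theorem~\ref{thm:exact} and the long exact sequence, we get short exact sequences
\[
0\to H_0(E^{e+1})\to H_0(E^e)\to\bigoplus_{K\ge H,\ \dim K=e}\overline W[K]\to0 .
\]
The poset for $e=0$ has least element~$H$, so $H_0(E^0)=W[H]$. Hence each $H_0(E^e)$ embeds in $W[H]$, and its image is $W_e[H]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}

Put $r=|I|$ and order~$I$. A face of $\Lk^\kappa_I(q)$ with type set $I\setminus J$ is a coset of $U_J(\F_q)$. So a $j$-cochain is a list of functions on $U_I(\F_q)$, one for each $J$ of size $r-1-j$, each invariant under right multiplication by $U_J(\F_q)$. Its norm is the average of the densities of their supports. For a $U$-module $M$ we accordingly put
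\[
C^j(M)=\bigoplus_{|J|=r-1-j}M^{U_J},
\]
with $\delta$ the signed sum of the inclusions $M^{U_J}\subseteq M^{U_{J\setminus\{i\}}}$. Then $C^\bullet(V)$ is the ultraproduct of the cochain complexes of the $\Lk^\kappa_I(q_n)$.

\begin{proposition}\label{prop:cube}
$C^\bullet(W)$ is exact at $C^j(W)$ for every $j\le r-2$.
\end{proposition}

\begin{proof}
If $K\ge U_J$, then $U_J$ normalizes $K$ and acts on $W[K]$ and $\overline W[K]$. Each vector of $W[U_J]$ is fixed by an internal normal subgroup of finite index in~$U_J$. We can average over the quotient, so taking $U_J$-invariants is exact on subquotients of $W[U_J]$.

Filter $C^\bullet(W)$ by the finitely many subcomplexes with terms $W_e[U_J]^{U_J}$. For algebraic $K$ put $S(K)=\{i\in I:U_i\le K\}$. By Lemma~\ref{lem:structure}(a), $U_J\le K$ if and only if $J\subseteq S(K)$. By Corollary~\ref{cor:graded}, the $e$th graded piece is a direct sum over the $K$ of dimension~$e$. The summand for $K$ has term $\overline W[K]^{U_J}$ at each $J\subseteq S(K)$, and $0$ at the other~$J$. It suffices to show that this summand is exact at all terms with $J\ne\emptyset$.

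Write $S=S(K)$ and $M=\overline W[K]$. Each vector of $M$ is fixed by a finite-index normal subgroup of~$U_S$. By Lemma~\ref{lem:structure}(b), the commutator subgroup of $U_S$ acts trivially on~$M$. Hence the averaging projections $M\to M^{U_i}$, for $i\in S$, commute. They give a decomposition $M=\bigoplus_{T\subseteq S}M_T$, where the $i$th projection is the identity on $M_T$ if $i\in T$ and zero otherwise. By Lemma~\ref{lem:structure}(a), $M^{U_J}=\bigoplus_{T\supseteq J}M_T$.

Up to signs, the part of the complex belonging to $M_T$ is the augmented chain complex of the simplex on~$T$, with coefficients in~$M_T$. It is exact if $T\ne\emptyset$. If $T=\emptyset$, its only term has $J=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Suppose the theorem fails. Then for some fixed $0\le j\le r-2$ there are $q_n\to\infty$, groups $\Gamma_n$ as above, and $j$-cochains $f_n$ on $\Lk^\kappa_I(q_n)$ with
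\[
\dist(f_n,B^j)>n\,\|\delta f_n\| .
\]
Let $f\in C^j(V)$ be their ultraproduct, and take $\eps=\|\delta f\|$. The image of $f$ in $C^j(W)$ is a cocycle, so it is a coboundary by Proposition~\ref{prop:cube}. By Lemma~\ref{lem:lift} there are $g\in C^{j-1}(V)$ and $C\in\N$ with $\|f-\delta g\|\le C\eps$. By transfer, $\dist(f_n,B^j)\le C\|\delta f_n\|$ for infinitely many~$n$. This is a contradiction.
\end{proof}

\section{Exactness of the complex of fixed spaces}\label{sec:exact}

We now prove Theorem~\ref{thm:exact}. Fix $K_0$, write $D=D(K_0)$, and let $N$ be the normalizer of $K_0$ in~$U$. It is an internal nilpotent group. It acts on $D$ by conjugating the chains and translating the coefficients.

\subsection{Tame maps}

The group $D_s$ is an infinite direct sum, so we need a notion of uniformly bounded families of its elements.

\begin{definition}
A \emph{block} is a pair $\tau=(\sigma,A)$, where $\sigma=(K_1,\dots,K_s)$ is a chain indexing $D_s$ and $A$ is an internal normal subgroup of finite index in~$K_s$. An \emph{expression} is a finitely supported family $(v_\tau)$ with $v_{(\sigma,A)}\in V^A$. Its \emph{value} in $D_s$ has, as its coefficient at~$\sigma$, the image of $\sum_Av_{(\sigma,A)}$ in~$W$. The expression has \emph{complexity at most~$C$} if it has at most $C$ nonzero entries and, in each of their blocks, $[K_s:A]\le C$ and the $K_i$ are cut out by equations of degree at most~$C$.

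A map from an internal set to $D_s$ is \emph{tame} if, for some~$C$, it is the value of an internal map into the expressions of complexity at most~$C$.
\end{definition}

By Fact~\ref{fact:alg}(a), the expressions of complexity at most $C$ form an internal set. Every element of $D_s$ is the value of an expression, by Lemma~\ref{lem:lift}. Tameness is preserved by sums, by~$\partial$, by composition with internal maps, and by multiplication with an internal $N$-valued map.

\begin{lemma}\label{lem:tamelift}
If $c:T\to D_s$ is tame and every $c(x)$ is a boundary, then $c=\partial b$ for a tame $b:T\to D_{s+1}$.
\end{lemma}

\begin{proof}
Fix an internal family of expressions for~$c$. Let $T_C$ be the set of $x\in T$ for which some expression of complexity at most $C$ has boundary within $C\eps$ of the expression for~$c(x)$, at every chain~$\sigma$. The sets $T_C$ are internal and increasing, and they cover~$T$. By saturation $T=T_C$ for some~$C$. Choose the expressions internally.
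\end{proof}

\begin{lemma}\label{lem:acyclic}
Let $L\le N$ be internal and $a\ge1$. If $c:L^{a+1}\to D_s$ is tame and $L$-equivariant with $\delta c=0$, then $c=\delta b$ for a tame $L$-equivariant $b:L^a\to D_s$.
\end{lemma}

\begin{proof}
We first single out a canonical kind of expression. Let $K$ be algebraic, and let $A_0\le A$ be internal normal subgroups of finite index in~$K$. In $\mathbb C[K/A_0]$, let $e_A$ be the sum of the primitive central idempotents of the irreducible characters with kernel exactly $A/A_0$. This set of characters is Galois stable, so $e_A$ has coefficients in $\Z[1/|K/A_0|]$ and acts on $V^{A_0}$. The $e_A$ are orthogonal, they sum to~$1$, and they are compatible with shrinking~$A_0$. Thus
\[
V[K]=\bigoplus_Ae_AV[K],\qquad e_AV[K]\subseteq V^A .
\]
This decomposition is compatible with conjugation. Each $e_A$ preserves $V[K]\cap V_\eps$, since on any given vector it acts as a finite combination of translations.

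Call an expression \emph{canonical} if $v_{(\sigma,A)}\in e_AV[K_s]$ for every block. Canonical expressions form an $N$-module, and one has value $0$ only if all its entries lie in~$V_\eps$. Any expression of complexity at most $C$ can be made canonical by an internal procedure. This keeps its value, and the new complexity is bounded in terms of~$C$.

Now represent $c$ by canonical expressions on the tuples with first entry~$1$, and extend equivariantly. This gives an internal equivariant map $\tilde c$ of bounded complexity. Each $\delta\tilde c(\tup)$ is canonical with value~$0$. By saturation there is one $C$ such that all entries of all $\delta\tilde c(\tup)$ have norm at most~$C\eps$.

The blocks that occur in $\tilde c$ form an internal $L$-invariant set. Let $\Omega$ be the disjoint union of the coset spaces $U/A$ over these blocks $(\sigma,A)$. An element $l\in L$ sends the point $yA$ of block $\tau$ to the point $yAl^{-1}$ of block~$l\tau$. Then $\tilde c$ is an equivariant map into the internal functions $\Omega\to\Gamma$. By transfer, Lemma~\ref{lem:stable} applies with $\gamma=C\eps$. It gives an internal equivariant $\tilde b$ of bounded complexity such that all entries of $\tilde c-\delta\tilde b$ lie in~$V_\eps$. Let $b$ be the value of~$\tilde b$.
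\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}

Suppose $H_s(D)\ne0$ for some $s\ge1$, and take the largest such~$s$. Let $\mathcal A$ be the family of internal finite-index subgroups of algebraic groups $H$ with $K_0<H\le N$.

\paragraph*{Step 1: A nonzero class is fixed by some $L\in\mathcal A$.}
Consider a generator $(K_1,\dots,K_s;w)$ of~$D_s$, with $w$ fixed by an internal finite-index subgroup $A\le K_s$. By Fact~\ref{fact:alg}(b) there is an algebraic $H$ with $K_0<H\le K_1\cap N$. The group $H$ lies in each of $K_1,\dots,K_s$, so it normalizes them. Hence $H\cap A\in\mathcal A$ fixes the generator. Lemma~\ref{lem:nilpotent} now applies to the subquotient $H_s(D)$ of~$D_s$. It gives a cycle $z\in D_s$ whose class is nonzero and is fixed by some $L\in\mathcal A$.

\paragraph*{Step 2: The class contains an $L$-invariant cycle.}
Put $c_0(l)=lz$. We construct tame equivariant maps $c_a:L^{a+1}\to D_{s+a}$ with
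\[
\partial c_{a+1}=\delta c_a\qquad(a\ge0).
\]
The values of $\delta c_0$ are boundaries, because the class of $z$ is fixed. For $a\ge1$ we have $\partial\delta c_a=\delta\delta c_{a-1}=0$. So the values of $\delta c_a$ are cycles in $D_{s+a}$, and they are boundaries by the maximality of~$s$. In both cases, apply Lemma~\ref{lem:tamelift} on the tuples with first entry~$1$, and extend equivariantly to get $c_{a+1}$.

Since $D$ is bounded, $\delta c_a=0$ for some~$a$. If $a\ge1$, write $c_a=\delta b$ by Lemma~\ref{lem:acyclic}, and replace $c_{a-1}$ by $c_{a-1}-\partial b$. This leaves $\partial c_{a-1}$ unchanged and makes $\delta c_{a-1}=0$. Repeating, we reach $\delta c_0=0$, having changed $c_0$ only by boundaries. Now $c_0$ is constant and equivariant, so its value is an $L$-invariant cycle homologous to~$z$. We rename this cycle~$z$.

\paragraph*{Step 3: The cycle is a boundary.}
Let $H$ be the algebraic group in which $L$ has finite index, and write $z=\sum_\sigma(\sigma;w_\sigma)$. The group $L$ permutes the finitely many chains $\sigma$ with $w_\sigma\ne0$. So a finite-index subgroup of $H$ normalizes every member of these chains, and by Fact~\ref{fact:alg}(c) so does~$H$. Hence $L$ fixes each such $\sigma=(K_1,\dots,K_s)$, and therefore fixes~$w_\sigma$. Lemma~\ref{lem:join} gives $w_\sigma\in W[K_s\vee H]$.

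Write $K^*=K\vee H$. Let $D'\subseteq D$ be the subcomplex spanned by the elements $(K_1,\dots,K_k;w)$ such that $H$ normalizes every~$K_i$ and $w\in W[K_k^*]$. We have shown that $z\in D'$. Read a sequence with a repeated subgroup as~$0$, and define maps on $D'$ by
\begin{align*}
\phi(K_1,\dots,K_k;w)&=(K_1^*,\dots,K_k^*;w),\\
P(K_1,\dots,K_k;w)&=\sum_{i=1}^k(-1)^{i-1}(K_1,\dots,K_i,K_i^*,\dots,K_k^*;w),\\
Q(K_1,\dots,K_k;w)&=-(H,K_1^*,\dots,K_k^*;w).
\end{align*}
They take values in~$D'$, because $H>K_0$ and $w\in W[K_k^*]$. The standard prism and cone identities give $\partial P+P\partial=\id-\phi$ and $\partial Q+Q\partial=\phi$. Hence $z=\partial(Pz+Qz)$. This contradicts Step~1, and proves the theorem. \qed

\appendix

\section{Why the characteristic must be invertible}

This appendix proves Theorem~\ref{thm:sharp}. All groups are now over $\F_q$, with $q$ odd. Both examples come from a link whose group is a proper quotient of the unipotent group of another root system.

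\begin{lemma}\label{lem:cover}
Let $\widetilde U\to U_I$ be a surjection whose kernel $R$ is an elementary abelian $p$-group. Suppose there are subgroups $\widetilde U_J$, for $J\subsetneq I$, that map isomorphically onto the $U_J$ and respect inclusions. Suppose that $a\in\widetilde U_{I\setminus\{i\}}$ and $b\in\widetilde U_{I\setminus\{j\}}$ have commutator $z\in R\setminus\{1\}$. Then there is a nonzero class in $H^1(\Lk^\kappa_I(q);\F_p)$. If $R$ is central, every cocycle in this class is nonzero on at least a quarter of the edges of type $\{i,j\}$.
\end{lemma}

\begin{proof}
Consider the cell complex whose cells are the cosets of the $\widetilde U_J$. The normal subgroup $R$ meets each $\widetilde U_J$ trivially, so it acts freely, and the quotient is $\Lk^\kappa_I(q)$. Thus we have a regular covering with group~$R$. Put $P=\widetilde U_{I\setminus\{i\}}$ and $P'=\widetilde U_{I\setminus\{j\}}$. The path
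\[
P',\quad P,\quad aP',\quad abP,\quad aba^{-1}P'=zP'
\]
projects to a closed walk with monodromy~$z$. Choose a homomorphism $\chi:R\to\F_p$ with $\chi(z)\ne0$. Composing the monodromy with $\chi$ gives a cohomology class that is nonzero on this walk.

If $R$ is central, every translate of the walk also has monodromy~$z$. So a cocycle in the class is nonzero on at least one of the four edges of each translate. Now use that $U_I$ is transitive on the edges of type $\{i,j\}$.
\end{proof}

\subsection{The small link of $B_3$}

Following~\cite{OS24}, let $I=\{\beta,\psi,\omega\}$ with $\beta=e_2-e_3$, $\psi=e_3$ and $\omega=-e_1$. The \emph{small link} is $\Lk^1_I(q)$, and its \emph{ungraded version} is $\Lk^0_I(q)$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(a)]
We have $U_I=M\rtimes H$, where $H=U_{\{\psi,\omega\}}$ and $M$ is the abelian group formed by the roots $\beta$, $\beta+\psi$, $\beta+2\psi$ and $\beta+\psi+\omega$. Write $M$ additively, with corresponding basis $m_0,m_1,m_2,m_3$. For a suitable choice of signs, the commutator formula gives the action
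\[
x_\psi(u):\ m_0\mapsto m_0+um_1+u^2m_2,\quad m_1\mapsto m_1+2um_2;\qquad\quad
x_\omega(v):\ m_1\mapsto m_1+2vm_3,
\]
with the other basis vectors fixed.

Let $\widetilde M$ be the group of quadratic forms in $X,Y,Z$ over $\F_q[t]$ in which the coefficients of $X^2$, $XY$, $Y^2$, $XZ$, $YZ$, $Z^2$ have degrees at most $\kappa$, $2\kappa$, $3\kappa$, $3\kappa$, $4\kappa$, $5\kappa$ respectively. The commutator $[x_\psi(u),x_\omega(v)]=x_{\psi+\omega}(\pm2uv)$ is central in~$H$, and $q$ is odd. So $H$ is a Heisenberg group, and it acts on $\widetilde M$ through the substitutions $x_\psi(u):X\mapsto X+uY$ and $x_\omega(v):Y\mapsto Y+vZ$. Put $\widetilde U=\widetilde M\rtimes H$. (This is the unipotent group of type~$C_3$.)

The forms involving only $YZ$ and $Z^2$ make up a normal subgroup~$R$. Modulo~$R$, the forms $X^2$, $2XY$, $Y^2$, $XZ$ transform exactly as $m_0,m_1,m_2,m_3$ do. Hence $\widetilde U/R\cong U_I$. The group $U_{\{\beta,\psi\}}$ lifts using the forms in $X$ and~$Y$. The group $U_{\{\beta,\omega\}}$ lifts using the multiples of~$X^2$, and $H$ lifts to itself. These lifts respect inclusions. The commutator of $x_\omega(1)\in H$ with $Y^2\in\widetilde U_{\{\beta,\psi\}}$ is $2YZ+Z^2$, a nonzero element of~$R$. Lemma~\ref{lem:cover} applies.
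\end{proof}

\subsection{An edge link of $D_d$}

Let $d\ge5$ and $\kappa=1$. Take the base $\alpha_i=e_i-e_{i+1}$ for $i<d$ and $\alpha_d=e_{d-1}+e_d$, so that $\omega=-e_1-e_{d-1}$. Put $I=\{\omega,\alpha_1,\dots,\alpha_{d-2}\}$ and $\Lk=\Lk^1_I(q)$. This complex has dimension $d-2\ge3$. It is the link of an edge $\sigma=\{y,y'\}$ of type $\{\alpha_{d-1},\alpha_d\}$.

The set $I^+$ consists of the roots $e_i-e_j$ with $i<j\le d-1$ and the roots $-e_i-e_{d-1}$ with $i\le d-2$. These are the sums of consecutive terms of $\omega,\alpha_1,\dots,\alpha_{d-2}$, except for the total sum $-2e_{d-1}$. The roots $\pm e_i-e_{d-1}$ form an abelian normal subgroup of~$U_I$. The remaining roots form a unitriangular subgroup of $\mathrm{GL}_{d-2}$, which acts on it as the standard module plus its dual.

Let $\widetilde U$ be the group of upper unitriangular $d\times d$ matrices whose $(i,j)$ entry has degree at most $j-i$. Let $R$ be the central subgroup given by the $(1,d)$ entry. The last column and the first row of $\widetilde U/R$ are the same two modules, so $\widetilde U/R\cong U_I$. Each $U_J$ with $J\subsetneq I$ lifts to the corresponding block diagonal subgroup. The elementary matrices with a $1$ in positions $(1,d-1)$ and $(d-1,d)$ have a nontrivial commutator in~$R$. So Lemma~\ref{lem:cover} gives a $1$-cocycle $c$ on $\Lk$ over~$\F_p$, for which every cohomologous cocycle is nonzero on at least a quarter of the edges of type $\{\omega,\alpha_{d-2}\}$.

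\begin{proof}[Proof of Theorem~\ref{thm:sharp}(b)]
Order the types so that those of $y$ and $y'$ come first. Define a $3$-cochain $g$ on $\Cplx$ by $g(\sigma\cup\rho)=c(\rho)$ for edges $\rho$ of~$\Lk$, and $g=0$ elsewhere. It is a cocycle. Its norm is at most $w=|U_I|/|G|$, the fraction of top faces containing~$\sigma$. If $g$ is not a coboundary, we are done.

Otherwise let $f$ be any $2$-cochain with $\delta f=g$, and put $f_\sigma(v)=f(\sigma\cup\{v\})$. For each edge $\rho$ of $\Lk$ we have
\[
(c-\delta f_\sigma)(\rho)=f(\{y'\}\cup\rho)-f(\{y\}\cup\rho).
\]
Let $n$ be the number of edges $\rho$ of type $\{\omega,\alpha_{d-2}\}$ in~$\Lk$. The left side is nonzero for at least $n/4$ of them. So $f$ is nonzero on at least $n/4$ of the triangles $\{y\}\cup\rho$ and $\{y'\}\cup\rho$. Each face $\sigma\cup\rho$ lies in a $w/n$ fraction of the top faces. Removing $y$ or $y'$ enlarges the stabilizer by a factor of at least~$q^2$. Hence
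\[
\|f\|\ \ge\ \frac{q^2w}{4\binom{d+1}3}\ \ge\ \frac{q^2}{4\binom{d+1}3}\,\|\delta f\| .
\]
This holds for every $f$ with $\delta f=g$, so the same lower bound holds for $\dist(f,Z^2)$. The $2$-cocycle expansion is therefore at most $4\binom{d+1}3/q^2$. Since $3\le d-2$, both alternatives concern degrees covered by Theorem~\ref{thm:main}. Taking $q$ and then $m$ large shows that its conclusion fails over~$\F_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(c)]
If $p$ is invertible in~$\Gamma$, apply Theorem~\ref{thm:key}. For the converse, Theorem~\ref{thm:key} with rational coefficients shows that $H_1(\Lk;\Z)$ is finite for large~$q$. It maps onto $\F_p$, so it has a direct summand $\Z/p^k$ with $k\ge1$. If $\Gamma$ has an element of order~$p$, then $H^1(\Lk;\Gamma)\ne0$. If $p\Gamma\ne\Gamma$, then by the universal coefficient theorem $H^2(\Lk;\Gamma)$ contains $\mathrm{Ext}(\Z/p^k,\Gamma)=\Gamma/p^k\Gamma\ne0$. As $\dim\Lk\ge3$, in neither case is $\Lk$ a coboundary expander over~$\Gamma$.
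\end{proof}

\end{document}
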